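\documentclass{amsart}
\usepackage{amsthm, amssymb, amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\NF}{\mathrm{NF}}
\newcommand{\nm}{\mathrm{N}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
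\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{Counting towers of number fields of all degrees by discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of number fields of all degrees with discriminant at most $X$ is expected to be asymptotic to $cX$. In this paper we prove such an asymptotic formula for the fields reached from a given number field by arbitrarily long towers of Galois, radical and cubic extensions. We also prove it for constructible fields, for radical towers and for fields with nilpotent Galois closure. In each case infinitely many degrees contribute to the main term. The proof rests on bounds for the number of quadratic and cubic extensions of a number field in which the implied constants do not depend on its degree.
\end{abstract}
\maketitle

\section{Introduction} \label{Sec1}

\subsection{Counting number fields of all degrees} \label{Sub11}

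By the theorems of Hermite and Minkowski, only finitely many number fields have discriminant below a given bound, even when the degree is not fixed. We regard number fields as subfields of $\overline{\bQ}$ and write $\NF$ for the set of all of them. Let $D_K$ be the absolute value of the discriminant of $K$, and put $D_{K/F} := D_K/D_F^{[K:F]}$ for an extension $K/F$. For $\cF \subseteq \NF$, let
$$
N(\cF; X) := \# \{ K \in \cF : D_K \leq X \}.
$$
The following expectation is folklore; see \cite[Section 1]{LO24}.

\begin{conjecture} \label{conj1a}
There is a constant $c>0$ such that $N(\NF; X) \sim cX$.
\end{conjecture}

In a fixed degree $n$, a linear asymptotic is classical for $n=2$, and is due to Davenport--Heilbronn \cite{DH71} for $n=3$ and to Bhargava \cite{Bha05, Bha10} for $n=4,5$. Conjecture \ref{conj1a} has an additional difficulty, because the degree of $K$ can be as large as a constant times $\log D_K$. Lemke Oliver \cite[Corollary 1.9]{LO23} proved that $N(\NF; X) \leq 2X^{9(\log \log X)^3}$. In \cite{LO24} he obtained the first asymptotic formula for a family of unbounded degree, namely the Galois extensions of a number field. The main term there comes entirely from quadratic extensions.

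\subsection{Counting towers of number fields} \label{Sub12}

Call an extension $K/F$ \emph{radical} if $K=F(\alpha)$ with $\alpha^n \in F$ for some $n \geq 1$. Throughout the paper, $\cS$ is a subset of
$$
\{ \text{quadratic}, \ \text{cubic}, \ \text{radical}, \ \text{Galois} \}
$$
which contains ``quadratic'', and an \emph{$\cS$-extension} is an extension of one of the types in $\cS$. For $\cB \subseteq \NF$, let $\cT_{\cS}(\cB)$ be the set of fields $K$ admitting a tower
$$
K_0 \subseteq K_1 \subseteq \cdots \subseteq K_r = K \qquad (r \geq 0)
$$
of $\cS$-extensions with $K_0 \in \cB$. Neither the length of the tower nor the degrees of its steps are bounded. We write $\cT_{\cS}(k)$ when $\cB = \{k\}$.

For example, if $\cS = \{ \text{quadratic} \}$, then $\cT_{\cS}(\bQ)$ consists of the fields generated by a number constructible with straightedge and compass. If $\cS = \{ \text{quadratic}, \text{radical} \}$, it consists of the fields obtained by successively extracting roots. If $\cS$ contains ``Galois'', it contains all Galois number fields and every layer of their Hilbert class field towers.

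For towers of fixed degree, a standard method is to count the last step over each possible base $F$ and then sum over $F$. It was used by Cohen--Diaz y Diaz--Olivier \cite{CDO02} for $D_4$, by Kl\"uners \cite{Klu12} for $C_2 \wr H$, and by Alberts--Lemke Oliver--Wang--Wood \cite{ALOWW25} for $S_3 \wr H$ and many other groups. The method needs bounds for
$$
N_m(F; Y) := \# \{ K \supseteq F : [K:F]=m, \ D_{K/F} \leq Y \}
$$
which are uniform in $D_F$. For $m=3$, such a bound was proved by Lemke Oliver--Wang--Wood \cite[Section 3]{LOWW21}.

The implied constants in these works depend on $d=[F:\bQ]$, and this prevents a summation over all degrees. Even a constant of the form $C^d$ with unspecified $C$ would not suffice. Indeed, in an infinite class field tower \cite{GS64} the number $C^d$ is a fixed power of $D_F$.

\subsection{Main results and outline of the paper} \label{Sub13}

Let $(r_1, r_2)$ be the signature of $F$ and $\kappa_F$ be the residue of $\zeta_F(s)$ at $s=1$. Define
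$$
c_2(F) := \frac{\kappa_F}{2^{r_2} \zeta_F(2) D_F^2}, \qquad
c_3(F) := \frac{3 \kappa_F}{2 \zeta_F(3) D_F^3} \left( \frac{2}{3} \right)^{r_1} \left( \frac{1}{6} \right)^{r_2}.
$$
Put $c_{\cS}(F) := c_2(F)+c_3(F)$ if $\cS$ contains ``cubic'', and $c_{\cS}(F) := c_2(F)$ otherwise. Our main theorem establishes the analogue of Conjecture \ref{conj1a} for all the families $\cT_{\cS}(k)$.

\begin{theorem} \label{thm1b}
Let $k$ be a number field.
\begin{enumerate}
\item (Theorem \ref{thm42a}) The series $c := \sum_{F \in \cT_{\cS}(k)} c_{\cS}(F)$ converges, and
$$
N(\cT_{\cS}(k); X) \sim cX.
$$
\item (Corollary \ref{cor42b}) The proportion of fields of degree at least $n$ in $\cT_{\cS}(k)$ tends to a limit $\mu_n$ as $X \to \infty$. There are constants $a, b>0$ such that $e^{-an} \ll_k \mu_n \ll_k e^{-bn}$.
\item (Corollary \ref{cor42c}) The number of extensions $K/k$ with nilpotent Galois closure and $D_K \leq X$ is asymptotic to $cX$, where $c$ is the constant in (1) for $\cS = \{ \text{quadratic} \}$.
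\end{enumerate}
\end{theorem}

Part (2) shows that, in contrast with \cite{LO24}, no finite set of degrees accounts for the main term. We do not prove Conjecture \ref{conj1a} itself; for instance, primitive quartic steps are not allowed in our towers. We do reduce it to the fields which are not a Galois, radical or cubic extension of any proper subfield (Corollary \ref{cor42d}).

The main input is the following pair of estimates.

\begin{theorem} \label{thm1c}
(Propositions \ref{prop31a} and \ref{prop32c}) There are absolute constants $\eta, C > 0$ such that
$$
N_2(F; Y) \leq C D_F^{1-\eta} Y \quad \text{and} \quad N_3(F; Y) \leq C D_F^{2-\eta} Y
$$
for every number field $F$ and every $Y \geq 1$.
\end{theorem}

Smaller exponents of $D_F$ are known when the degree of $F$ is fixed \cite{LOWW21}. The point of Theorem \ref{thm1c} is that $C$ is absolute, while the exponents stay below the thresholds $1$ and $2$ required for summing over $F$.

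For quadratic extensions, the danger comes from fields $F$ with many primes of small norm. Such primes force $D_F$ to be large, and the gain exceeds the loss. For cubic extensions, we follow \cite{LOWW21} in feeding a crude bound into the functional equation of the Shintani zeta function. Our crude bound is a version of Schmidt's bound \cite{Sch95} whose constant decays exponentially in $d$. It leads to two estimates, roughly $0.95^d D_F^2 Y$ and $C^d D_F^{1.99}Y$. Neither is sufficient alone, but a weighted geometric mean of them is.

Section \ref{Sec2} collects the tools from analysis and the geometry of numbers. In Section \ref{Sec3} we bound the number of possible steps above a given field. In Section \ref{Sec4} we sum these bounds and prove Theorem \ref{thm1b}.

Implied constants are absolute unless a dependence is indicated by a subscript. The letter $C$ denotes a positive absolute constant which may change from line to line. In Sections \ref{Sec2} and \ref{Sec3}, $F$ is a number field of degree $d$ and class number $h$, and we write $D := D_F$ and $\delta := D^{1/d}$. The letter $\sigma$ runs over the $d$ embeddings of $F$ into $\bC$.

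\section{Preliminaries} \label{Sec2}

\subsection{Discriminants and primes of small norm} \label{Sub21}

By Odlyzko's unconditional bound (see \cite{Odl90}), we have $\delta \geq 22.38 - o(1)$ as $d \to \infty$. Together with Hermite's theorem, this gives
\begin{equation} \label{eq21a}
\delta \geq 22 \text{ for all but finitely many } F, \qquad 22^d \ll D \text{ for all } F.
\end{equation}
The next lemma uses the positivity argument of Stark \cite{Sta74}. The resulting trade-off between small primes and the discriminant is studied systematically by Tsfasman and Vl\u{a}du\c{t} \cite{TV02}.

\begin{lemma} \label{lem21a}
There is an absolute $\ve_0>0$ such that $\zeta_F(1+\ve) \ll_{\ve} D^{0.244}$ for $0 < \ve \leq \ve_0$. Moreover,
$$
\kappa_F \ll D^{0.245} \quad \text{and} \quad 2^{r_1+r_2} h \ll D^{0.745}.
$$
\end{lemma}

\begin{proof}
Let
$$
\Xi(s) := s(s-1) D^{s/2} \bigl( \pi^{-s/2} \Gamma(s/2) \bigr)^{r_1} \bigl( (2\pi)^{-s} \Gamma(s) \bigr)^{r_2} \zeta_F(s).
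$$
For real $s \geq 1$, the Hadamard product gives $\frac{\Xi'}{\Xi}(s) = \sum_{\rho} \re \frac{1}{s-\rho} \geq 0$. Put $\psi := \Gamma'/\Gamma$. Since $\psi(\frac{1}{2}) - \log \pi = -3.108\ldots$ and $\psi(1) - \log 2\pi = -2.415\ldots$, it follows that
\begin{equation} \label{eq21b}
-2 \frac{\zeta_F'}{\zeta_F}(1+\ve) \leq \log D - 2.4d + O(\ve^{-1})
\end{equation}
for small $\ve$. Write $\log \zeta_F(s) = \sum_q a_q q^{-s}$, where $q=p^j$ runs over the prime powers. Then $0 \leq a_q \leq d/j$, so
$$
4.1 \log \zeta_F(1+\ve) + 2 \frac{\zeta_F'}{\zeta_F}(1+\ve)
= \sum_q \frac{a_q (4.1 - 2 \log q)}{q^{1+\ve}}
\leq d \sum_{q \in \{2,3,4,5,7\}} \frac{4.1 - 2 \log q}{jq} < 2.37d.
$$
Adding \eqref{eq21b}, we obtain $\zeta_F(1+\ve)^{4.1} \ll_{\ve} D$, which proves the first claim.

The two gamma factors in $\Xi$ are decreasing near $s=1$. Hence $\Xi(1) \leq \Xi(1+\ve)$ implies $\kappa_F \ll D^{\ve/2} \zeta_F(1+\ve)$, and the second claim follows. By Zimmert \cite{Zim81}, the regulator of $F$ divided by the number of its roots of unity is bounded below by a positive absolute constant. The class number formula now gives $2^{r_1+r_2}h \ll \kappa_F D^{1/2}$.
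\end{proof}

\subsection{Counting ideals} \label{Sub22}

We need a smoothing argument which loses only an exponential factor in $d$.

\begin{lemma} \label{lem22a}
Let $\Phi(s) = \sum a_n n^{-s}$ have nonnegative coefficients and converge for $\re s>1$. Suppose that $\Phi$ continues meromorphically to $\re s \geq -\frac{1}{2}$, with finitely many poles and polynomial growth in vertical strips, and that $|\Phi(-\frac{1}{2}+it)| \leq M (1+|t|)^{4d}$. Then for $\lambda>0$ and $Y \geq 1$,
$$
\sum_{n \leq Y} a_n \leq 2 \sum_{\re s > -1/2} \Res \left( \Phi(s) \frac{Y^s e^{\lambda d s^2}}{s} \right) + C_{\lambda}^d M Y^{-1/2},
$$
where $C_{\lambda}$ depends only on $\lambda$.
\end{lemma}

\begin{proof}
The function
$$
W(x) := \frac{1}{2\pi i} \int_{(2)} x^s e^{\lambda d s^2} \frac{ds}{s} = \frac{1}{\sqrt{4\pi \lambda d}} \int_{-\infty}^{\log x} e^{-u^2/(4\lambda d)} \, du
$$
is positive, and is at least $\frac{1}{2}$ for $x \geq 1$. So the left-hand side is at most $2\sum a_n W(Y/n)$. Now move the line of integration to $\re s = -\frac{1}{2}$, and note that $(1+|t|)^4 e^{\lambda(1/4 - t^2)}$ is bounded and integrable.
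\end{proof}

\begin{lemma} \label{lem22b}
The number $I(Y)$ of nonzero ideals of $\cO_F$ of norm at most $Y$ satisfies $I(Y) \ll D^{1/4}Y$.
\end{lemma}

\begin{proof}
By the functional equation, Lemma \ref{lem22a} applies to $\zeta_F$ with $M = C^d D$. Taking $\lambda = 0.01$ and using $\zeta_F(0) \leq 0$, we get
$$
I(Y) \leq 2 e^{0.01d} \kappa_F Y + C^d D \ll D^{1/4}Y + D^A
$$
for an absolute constant $A$, by \eqref{eq21a} and Lemma \ref{lem21a}. This is enough if $Y \geq D^A$. If $Y \leq D^A$, then $I(Y) \leq \zeta_F(1+\ve) Y^{1+\ve} \ll_{\ve} D^{0.244 + A\ve}Y$, and we fix a small $\ve$.
\end{proof}

\subsection{Lattices attached to an extension} \label{Sub23}

For a number field $L$, we give $L \otimes \bR$ the Euclidean norm $\|x\|^2 = \sum_{\tau : L \to \bC} |\tau x|^2$. Then $\cO_L$ has covolume $D_L^{1/2}$. Suppose that $[L:F]=m$ and put $T_{\sigma}(x) := \sum_{\tau \mid \sigma} |\tau x|^2$. Let $V$ be the kernel of $\Tr_{L/F}$ on $L \otimes \bR$, which is the orthogonal complement of $F \otimes \bR$. It is an orthogonal sum over the infinite places $v$ of $F$. The summand at $v$ has dimension $(m-1)[F_v : \bR]$, and on it $\|x\|^2 = [F_v:\bR] T_{\sigma}(x)$ for any $\sigma$ inducing $v$.

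The orthogonal projection of $\cO_L$ to $V$ is the lattice
$$
\cL_{L/F} := \left\{ \theta - \tfrac{1}{m} \Tr_{L/F} \theta : \theta \in \cO_L \right\}.
$$
The kernel $\cO_F$ of the projection has covolume $(m^d D)^{1/2}$ for the norm of $L \otimes \bR$. Therefore
\begin{equation} \label{eq23a}
\mathrm{covol}(\cL_{L/F}) = \left( \frac{D_L}{m^d D} \right)^{1/2}.
\end{equation}

Fix a set of representatives for the $m^d$ classes in $\cO_F/m\cO_F$. Every $x \in \cL_{L/F}$ can be written as $\theta - t/m$, where $\theta \in \cO_L$ and $t$ is one of these representatives. Let $g(z) = z^m + b_2 z^{m-2} + \cdots + b_m$ be the characteristic polynomial of $x$ over $F$. Since $g(z-t/m) \in \cO_F[z]$,
\begin{equation} \label{eq23b}
b_j \text{ lies in a coset of } \cO_F \text{ determined by } t, b_2, \ldots, b_{j-1}.
\end{equation}

\begin{lemma} \label{lem23a}
Let $\Omega$ be a coset of $\cO_F$ in $F$.
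\begin{enumerate}
\item At most $(2r+1)^d$ elements $a \in \Omega$ satisfy $|\sigma a| \leq r$ for all $\sigma$.
\item If $u \geq 0.475 \delta$, then $\sum_{a \in \Omega} e^{-\pi \|a\|^2/u^2} \ll u^d D^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Two distinct elements of $\Omega$ differ by at least $1$ in some embedding. So the open polydiscs of radius $\frac{1}{2}$ around them are disjoint, and we compare volumes.

\item Let $\cL$ be the dual lattice of $\cO_F$ dilated by $u$, and put $\Theta := \sum_{b \in \cL} e^{-\pi \|b\|^2}$. By Poisson summation, the sum is at most $u^d D^{-1/2} \Theta$. The dual lattice of $\cO_F$ is the complex conjugate of the inverse different, whose nonzero elements have absolute norm at least $D^{-1}$. By the AM--GM inequality, every nonzero $b \in \cL$ satisfies $\|b\| \geq \sqrt{d} \, u/\delta > 0.47 \sqrt{d}$.

By \cite[Lemma 1.5]{Ban93}, for $c \geq (2\pi)^{-1/2}$ the vectors of length greater than $c\sqrt{d}$ contribute at most $(c \sqrt{2\pi e} \, e^{-\pi c^2})^d \Theta$ to $\Theta$. Taking $c=0.47$ gives $\Theta - 1 \leq 0.98 \Theta$, so $\Theta \leq 50$. \qedhere
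\end{enumerate}
\end{proof}

\subsection{Shintani zeta functions} \label{Sub24}

A \emph{signature} $\alpha$ assigns a sign to each real place of $F$. The sign $+$ stands for the algebra $\bR^3$ and the sign $-$ stands for $\bR \times \bC$. Let
$$
\xi_{\alpha}(s) := \sum_R \frac{\nm(\mathrm{disc} \, R)^{-s}}{|\Aut R|},
$$
where $R$ runs over the isomorphism classes of nondegenerate cubic rings over $\cO_F$ of signature $\alpha$. Let $\widehat{\xi}_{\alpha}(s)$ be the part of this sum over the rings in which every trace lies in $3\cO_F$. The following facts are due to Shintani \cite{Shi72} for $F=\bQ$, and to Wright \cite{Wri85} and Datskovsky--Wright \cite{DW86} in general. See also \cite[Section 3]{LOWW21}.

\begin{proposition} \label{prop24a}
\begin{enumerate}
\item For $\re s>1$,
$$
\xi_{\alpha}(s) = \zeta_F(4s) \zeta_F(6s-1) \sum_E \frac{D_{E/F}^{-s}}{|\Aut E|} \cdot \frac{\zeta_E(2s)}{\zeta_E(4s)},
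$$
where $E$ runs over the isomorphism classes of \'etale cubic $F$-algebras of signature $\alpha$.

\item After multiplication by $(s-1)(s-\frac{5}{6})$, both $\xi_{\alpha}$ and $\widehat{\xi}_{\alpha}$ are entire of finite order. The explicit formulas for the residues give
$$
0 < \Res_{s=1} \xi_{\alpha} \leq \zeta_F(2) \kappa_F \quad \text{and} \quad |\Res_{s=5/6} \xi_{\alpha}| \leq C^d |\zeta_F(\tfrac{1}{3})| \kappa_F.
$$

\item We have
$$
\xi_{\alpha}(1-s) = D^{4s-2} \left( \frac{3^{6s-2}}{\pi^{4s}} \Gamma(s)^2 \Gamma(s-\tfrac{1}{6}) \Gamma(s+\tfrac{1}{6}) \right)^d \sum_{\beta} c_{\alpha\beta}(s) \widehat{\xi}_{\beta}(s).
$$
Here the matrix $(c_{\alpha\beta})$ is a tensor product over the infinite places. Its factors at a real place (in the order $+,-$) and at a complex place are
$$
\frac{1}{2} \begin{pmatrix} \sin 2\pi s & \sin \pi s \\ 3 \sin \pi s & \sin 2\pi s \end{pmatrix}
\quad \text{and} \quad
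\sin^2(\pi s) \sin(\pi s - \tfrac{\pi}{6}) \sin(\pi s + \tfrac{\pi}{6}).
$$
\end{enumerate}
\end{proposition}

We diagonalize the functional equation as in \cite{DW86}. Let $r(\alpha)$ be the number of signs $+$ in $\alpha$, and put
$$
\xi(s) := \sum_{\alpha} 3^{r(\alpha)/2} \xi_{\alpha}(s), \qquad \widehat{\xi}(s) := \sum_{\alpha} 3^{r(\alpha)/2} \widehat{\xi}_{\alpha}(s).
$$
The coefficients of $\widehat{\xi}$ are nonnegative and do not exceed those of $\xi$. Define $\gamma := \gamma_1^{r_1} \gamma_2^{r_2}$, where
$$
\gamma_1(s) := \left( \frac{54}{\pi^2} \right)^s \Gamma(s) \Gamma(\tfrac{s}{2} - \tfrac{1}{12}) \Gamma(\tfrac{s}{2} + \tfrac{1}{12}), \qquad
\gamma_2(s) := \left( \frac{729}{\pi^4} \right)^s \Gamma(s)^2 \Gamma(s - \tfrac{1}{6}) \Gamma(s + \tfrac{1}{6}).
$$
The row $(\sqrt{3}, 1)$ is a left eigenvector of the $2 \times 2$ matrix above, with eigenvalue
$$
2 \sin (\pi s) \cos \bigl( \tfrac{\pi}{2}(s-\tfrac{1}{6}) \bigr) \cos \bigl( \tfrac{\pi}{2}(s+\tfrac{1}{6}) \bigr).
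$$
By the reflection and duplication formulas, $\Lambda(s) := D^{2s} \gamma(s) \xi(s)$ and $\widehat{\Lambda}(s) := D^{2s} \gamma(s) \widehat{\xi}(s)$ therefore satisfy
\begin{equation} \label{eq24a}
\Lambda(1-s) = 3^d \widehat{\Lambda}(s).
\end{equation}
The function $\gamma$ is holomorphic for $\re s > \frac{1}{6}$. Hence $\Lambda$ is holomorphic apart from at most simple poles at $0$, $\frac{1}{6}$, $\frac{5}{6}$ and $1$. Since $\gamma$ has a pole of order $d$ at $0$, we also have
\begin{equation} \label{eq24b}
\xi(0)=0 \quad \text{if } d \geq 2.
\end{equation}

Finally, we recall the asymptotics over a fixed base. Note that a non-Galois cubic extension is counted together with its two conjugates.

\begin{proposition} \label{prop24b}
(\cite{DW88}) For fixed $F$ and $m \in \{2,3\}$, we have $N_m(F; X/D^m) \sim c_m(F) X$.
\end{proposition}

\section{Counting extensions uniformly in the base field} \label{Sec3}

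\subsection{Quadratic extensions} \label{Sub31}

For a prime $p$, the valuations define a map $F^{\times}/F^{\times p} \to \bigoplus_{\fp} \bZ/p\bZ$. Its kernel is an extension of the $p$-torsion of the class group by $\cO_F^{\times}/\cO_F^{\times p}$, so
\begin{equation} \label{eq31a}
\Bigl| \ker \Bigl( F^{\times}/F^{\times p} \to \bigoplus_{\fp} \bZ/p\bZ \Bigr) \Bigr| \leq p^{r_1+r_2} h.
\end{equation}

\begin{proposition} \label{prop31a}
$N_2(F; Y) \ll D^{0.995} Y$.
\end{proposition}

\begin{proof}
If $K = F(\sqrt{a})$, then the product of the primes at which $a$ has odd valuation divides the relative discriminant. By \eqref{eq31a}, we have $N_2(F; Y) \leq 2^{r_1+r_2} h \, I(Y)$. Now apply Lemmas \ref{lem21a} and \ref{lem22b}.
\end{proof}

\subsection{Cubic extensions} \label{Sub32}

We begin with a bound of Schmidt type. To make its constant small, we replace Minkowski's theorem by Poisson summation with a positive definite weight.

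\begin{lemma} \label{lem32a}
If $\delta \geq 22$, then $N_3(F; Y) \ll 0.18^d D^{3/2} Y^{5/4}$ for all $Y \geq 1$.
\end{lemma}

\begin{proof}
Put $y := Y^{1/d}$ and $T := 0.81 \delta \sqrt{y}$. Let $K/F$ be a cubic extension with $D_{K/F} \leq Y$. By \eqref{eq23a}, the covolume of $\cL_{K/F}$ is at most $(\delta \sqrt{y/3})^d$. Define a function on $V$ by
$$
\phi(x) := \prod_{\sigma} \left( 1 - \sqrt{T_{\sigma}(x)/T} \right)_+^{3/2},
$$
where $a_+ := \max(a, 0)$. A real place contributes the factor $(1 - \|x\|/\sqrt{T})_+^{3/2}$ on $\bR^2$, with integral $\frac{8\pi}{35}T$. A complex place contributes $(1 - \|x\|/\sqrt{2T})_+^3$ on $\bR^4$, with integral $\frac{2\pi^2}{35}T^2$. Thus $\int_V \phi \geq (0.718 T)^d$.

The function $(1-\|x\|)_+^{\nu}$ on $\bR^n$ has nonnegative Fourier transform when $\nu \geq (n+1)/2$ \cite{Ask73, Gol81}. So the periodization of $\phi$ is continuous and has nonnegative Fourier coefficients. Its value at $0$ is therefore at least its mean, and
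\begin{equation} \label{eq32a}
\sum_{0 \neq x \in \cL_{K/F}} \phi(x) \geq (0.718 \cdot 0.81 \cdot \sqrt{3})^d - 1 \geq 0.007.
\end{equation}

Let $z^3+Pz+Q$ be the characteristic polynomial of $x \in \cL_{K/F}$. The three conjugates of $x$ above $\sigma$ can be written as $\omega^j a + \omega^{-j} b$, where $\omega = e^{2\pi i/3}$ and $a, b \in \bC$. Then $\sigma P = -3ab$, $\sigma Q = -(a^3+b^3)$ and $T_{\sigma}(x) = 3(|a|^2+|b|^2)$. Using $2|ab| \leq |a|^2+|b|^2$, we find
$$
4 |\sigma P|^3 + 27 |\sigma Q|^2 \leq T_{\sigma}(x)^3.
$$
The minimum of $-w^{-6} \log(1-w)$ on $(0,1)$ is $4.07\ldots$, so $(1-w)_+^{3/2} \leq e^{-6w^6}$ for $w \geq 0$. We also have $24w^3 \geq 9w^2 - \frac{3}{16}$ for $w \geq 0$. Hence
$$
\phi(x) \leq \prod_{\sigma} \exp \left( - \frac{24 |\sigma P|^3 + 162 |\sigma Q|^2}{T^3} \right)
\leq e^{3d/16} \exp \left( - \frac{\pi \|P\|^2}{u_1^2} - \frac{\pi \|Q\|^2}{u_2^2} \right),
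$$
where the norms are those of $F \otimes \bR$ and
$$
u_1 := \frac{\sqrt{\pi}}{3} T = (0.4785\ldots) \delta y^{1/2}, \qquad
u_2 := \sqrt{\frac{\pi}{162}} \, T^{3/2} = (0.1015\ldots) \delta^{3/2} y^{3/4}.
$$
Since $\delta \geq 22$, both $u_1$ and $u_2$ are at least $0.475 \delta$.

Now sum \eqref{eq32a} over $K$. A nonzero $x \in \cL_{K/F}$ generates $K$ over $F$, so each $(P, Q)$ comes from at most three pairs $(K, x)$. By \eqref{eq23b} and Lemma \ref{lem23a}(2), applied first to $Q$ and then to $P$,
\begin{equation*}
N_3(F; Y) \ll \frac{(3 e^{3/16} u_1 u_2)^d}{D} \leq 0.18^d D^{3/2} Y^{5/4}. \qedhere
\end{equation*}
\end{proof}

\begin{lemma} \label{lem32b}
Suppose that $\delta \geq 22$ and $Y \geq 1$.
\begin{enumerate}
\item There is an absolute $\ve_1>0$ such that $N_3(F; Y) \ll_{\ve} 0.95^d D^2 Y^{1+\ve}$ for $0 < \ve \leq \ve_1$.
\item $N_3(F; Y) \ll 14^d D^{1/4} Y + C^d D^{3/4} Y^{5/6} + C^d D^{11/2} Y^{-1/2}$.
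\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi(s) = \sum a_n n^{-s}$. Then $N_3(F; Y) \leq 3 \sum_{n \leq Y} a_n$. By Proposition \ref{prop31a}, the number of \'etale cubic algebras $E$ with $D_{E/F} \leq Y$ which are not fields is $O(DY)$. Since $D^{-1/2} \leq 0.22^d$, Lemma \ref{lem32a} shows that the number of all such algebras is $O(0.22^d D^{3/2} Y^{5/4})$. For real $s \geq \frac{5}{4}$, a comparison of Euler products gives
$$
\zeta_F(4s) \zeta_F(6s-1) \frac{\zeta_E(2s)}{\zeta_E(4s)} \leq \left( \zeta(5) \zeta(\tfrac{13}{2}) \frac{\zeta(5/2)^3}{\zeta(5)^3} \right)^d \leq 2.28^d.
$$
By Proposition \ref{prop24a}(1) and partial summation,
\begin{equation} \label{eq32b}
\xi(s_0) \ll_{s_0} 3^{r_1/2} (2.28 \cdot 0.22)^d D^{3/2} \qquad (s_0 > \tfrac{5}{4}).
\end{equation}

(1) Let $s_0 := \frac{5}{4} + \ve$ with $\ve \leq \frac{1}{4}$. The function
$$
f(s) := \Lambda(s) \frac{s(s-\frac{1}{6})(s-\frac{5}{6})(s-1)}{(s+2)^4}
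$$
is holomorphic and of finite order in the strip $1-s_0 \leq \re s \leq s_0$, where the rational factor has modulus at most $1$. We have $|f| \leq \Lambda(s_0)$ on the right edge. By \eqref{eq24a}, we have $|f| \leq 3^d \widehat{\Lambda}(s_0) \leq 3^d \Lambda(s_0)$ on the left edge. The distance from $1+\ve$ to the right edge is at most $\frac{1}{6}$ of the width of the strip. By the Phragm\'en--Lindel\"of principle, $\Lambda(1+\ve) \ll_{\ve} 3^{d/6} \Lambda(s_0)$. In other words,
$$
\xi(1+\ve) \ll_{\ve} 3^{d/6} D^{1/2} \frac{\gamma(\frac{5}{4}+\ve)}{\gamma(1+\ve)} \xi(s_0).
$$
Numerically,
$$
\frac{\gamma_1(5/4)}{\gamma_1(1)} = 0.898\ldots \quad \text{and} \quad \frac{\gamma_2(5/4)}{\gamma_2(1)} = 1.102\ldots.
$$
By continuity, $3^{r_1/2} \gamma(\frac{5}{4}+\ve)/\gamma(1+\ve) \leq 1.57^d$ when $\ve$ is smaller than an absolute constant. Since
$$
3^{1/6} \cdot 1.57 \cdot 2.28 \cdot 0.22 < 0.95,
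$$
the bound \eqref{eq32b} gives $\xi(1+\ve) \ll_{\ve} 0.95^d D^2$. It remains to note that $\sum_{n \leq Y} a_n \leq \xi(1+\ve) Y^{1+\ve}$.

(2) By \eqref{eq24a}, Stirling's formula and \eqref{eq32b} with $s_0 = \frac{3}{2}$,
$$
|\xi(-\tfrac{1}{2}+it)| \leq C^d D^4 (1+|t|)^{4d} \xi(\tfrac{3}{2}) \leq C^d D^{11/2} (1+|t|)^{4d}.
$$
So Lemma \ref{lem22a} applies, and we take $\lambda=1$. The assumption $\delta \geq 22$ forces $d \geq 2$, so there is no pole at $0$ by \eqref{eq24b}. Since $\sum_{\alpha} 3^{r(\alpha)/2} = (1+\sqrt{3})^{r_1}$, the pole at $1$ contributes at most
$$
2 \bigl( e (1+\sqrt{3}) \zeta(2) \bigr)^d \kappa_F Y \ll 14^d D^{1/4} Y.
$$
The Phragm\'en--Lindel\"of principle for the completed Dedekind zeta function in the strip $-\frac{1}{3} \leq \re s \leq \frac{4}{3}$ gives $|\zeta_F(\frac{1}{3})| \leq C^d D^{1/2}$. Hence the pole at $\frac{5}{6}$ contributes at most $C^d D^{3/4} Y^{5/6}$.
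\end{proof}

\begin{proposition} \label{prop32c}
There is an absolute constant $\eta>0$ such that $N_3(F; Y) \ll D^{2-\eta} Y$.
\end{proposition}

\begin{proof}
The finitely many fields with $\delta < 22$ are covered by Proposition \ref{prop24b}, so assume that $D \geq 22^d$. By Lemma \ref{lem32b}(2), there is an absolute constant $A$ such that $N_3(F; Y) \ll D^{5/4} Y$ for $Y \geq D^A$. Thus we may also assume that $1 \leq Y \leq D^A$.

Since $N_3(F; Y)$ is nondecreasing in $Y$, we can apply Lemma \ref{lem32b}(2) with $\max(Y, D^{3.2})$ in place of $Y$. This gives
$$
N_3(F; Y) \leq C^d (D^{3/4} Y + D^{3.95}).
$$
Combining this with Lemma \ref{lem32a} and
$$
\min (D^{3/2} Y^{5/4}, D^{3.95}) \leq (D^{3/2} Y^{5/4})^{4/5} (D^{3.95})^{1/5} = D^{1.99} Y,
$$
we obtain
\begin{equation} \label{eq32c}
N_3(F; Y) \leq C_1^d D^{1.99} Y
\end{equation}
for an absolute constant $C_1$. Choose $\vartheta \in (0,1)$ such that $C_1^{\vartheta} \, 0.95^{1-\vartheta} \leq 1$. The geometric mean of \eqref{eq32c} and Lemma \ref{lem32b}(1), with weights $\vartheta$ and $1-\vartheta$, gives
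$$
N_3(F; Y) \ll_{\ve} D^{2 - \vartheta/100 + A\ve} Y.
$$
Now take $\ve = \min(\ve_1, \vartheta/(200A))$.
\end{proof}

\subsection{Extensions of larger degree} \label{Sub33}

An extension of prime degree $p$ is \emph{pure} if it is generated by a $p$-th root of an element of $F$. Recall that $F$ has an extension $K$ of degree $n$ with $D_K \leq X$ only if $22^{dn} \ll X$, by \eqref{eq21a}. In particular $n \ll \log 2X$.

\begin{lemma} \label{lem33a}
\begin{enumerate}
\item The number of cyclic or pure cubic extensions $K/F$ with $D_K \leq X$ is $O_F(X^{3/4})$.
\item The number of cyclic or pure extensions $K/F$ of prime degree at least $5$ with $D_K \leq X$ is $O(X^{7/9})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be an odd prime. A class $a \in F^{\times}/F^{\times p}$ gives at most $p$ pure extensions. If $p \nmid v_{\fp}(a)$, then $\fp$ is totally ramified in them, so $\fp^{p-1}$ divides the relative discriminant. By \eqref{eq31a}, at most $p^d h$ classes have prescribed valuations modulo $p$.

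A cyclic extension of degree $p$ is determined by a homomorphism from the id\`ele class group to $\bZ/p\bZ$. At most $h$ such homomorphisms have prescribed restrictions to all the groups $\cO_{\fp}^{\times}$. There are at most $p$ possible restrictions if $\fp \nmid p$, and at most $p^{1+[F_{\fp}:\bQ_p]}$ if $\fp \mid p$. If the restriction is nontrivial, then again $\fp^{p-1}$ divides the relative discriminant.

Summing over the cyclic or pure extensions of degree $p$, we obtain
$$
\sum_K D_{K/F}^{-3/4} \leq 2 p^{d+1} h \prod_{\fp} \left( 1 + p \, \nm \fp^{-3(p-1)/4} \right).
$$
The product converges for $p=3$, which proves (1). For $p \geq 5$ it is at most $\exp(5d(\zeta(3)-1)) \leq 3^d$. Since $h \ll D^{3/4}$, the number of these extensions with $D_K \leq X$ is
$$
\ll p \left( 3p \, \delta^{-3(p-1)/4} \right)^d X^{3/4}.
$$
The quantity in parentheses is less than $1$ if $\delta \geq 22$, and otherwise $d = O(1)$. So the bound is $\ll p^{C} X^{3/4}$ in both cases. Summing over $p \ll \log 2X$ proves (2).
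\end{proof}

For nonabelian simple groups we pass to a subfield of small degree, as in \cite{LO24}, and use Schmidt's argument \cite{Sch95}. The explicit bound in \cite{LO24} grows faster than exponentially in $d$, so we cannot quote it.

\begin{lemma} \label{lem33b}
The number of Galois extensions $K/F$ with nonabelian simple Galois group and $D_K \leq X$ is $O(X^{2/3})$.
\end{lemma}

\begin{proof}
By a theorem of Lev \cite{Lev92}, a finite group of composite order $n$ has a proper subgroup of order at least $\sqrt{n}$. Let $n = [K:F]$ and let $L$ be the fixed field of a maximal subgroup containing such a subgroup. Then $m := [L:F]$ satisfies $5 \leq m \leq \sqrt{n}$. Moreover, $L/F$ has no intermediate field, its Galois closure is $K$, and $D_L \leq X^{m/n}$.

Define $R \geq 1$ by $R^{d(m-1)} = X^{m/(2n)}$. By \eqref{eq23a}, the lattice $\cL_{L/F}$ has covolume at most $R^{d(m-1)}$. The convex body $\{ x \in V : T_{\sigma}(x) \leq mR^2 \text{ for all } \sigma \}$ contains a cube of side $2R$. By Minkowski's theorem it contains a nonzero $x \in \cL_{L/F}$. Then $L=F(x)$, so $K$ is the splitting field of the characteristic polynomial of $x$.

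By Maclaurin's inequality, the coefficients of this polynomial satisfy $|\sigma b_j| \leq \binom{m}{j} R^j$. We have $3\binom{m}{j} \leq 2^m$ because $m \geq 5$. By \eqref{eq23b} and Lemma \ref{lem23a}(1), the number of possible polynomials for given $m$ and $n$ is at most
$$
m^d \prod_{j=2}^{m} (2^m R^j)^d \leq 2^{dm^2} X^{\frac{m(m+2)}{4n}} \leq 2^{dn} X^{0.35} \ll X^{0.6}.
$$
The last step uses $22^{dn} \ll X$. Finally, we sum over $m, n \ll \log 2X$.
\end{proof}

\section{Counting towers of all degrees} \label{Sec4}

\subsection{Upper bound for \texorpdfstring{$N(\cT_{\cS}(\cB); X)$}{the number of towers}} \label{Sub41}

Call a proper extension $K/F$ \emph{basic} if it is of one of the following kinds:
\begin{enumerate}
\item[(i)] quadratic or cubic;
\item[(ii)] cyclic or pure of prime degree at least $5$, or Galois with nonabelian simple group;
\item[(iii)] generated by a root of unity of prime order.
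\end{enumerate}

\begin{lemma} \label{lem41a}
Every $K \in \cT_{\cS}(\cB) \setminus \cB$ is a basic extension of some $F \in \cT_{\cS}(\cB)$. If $\cS$ does not contain ``cubic'', then $F$ can be chosen so that $K/F$ is cyclic or pure whenever it is cubic.
\end{lemma}

\begin{proof}
A composition series refines a Galois step into Galois steps with simple groups. A radical step is refined into steps $F(\alpha)/F$ with $\alpha^p = a \in F$ and $p$ prime. If $a$ is not a $p$-th power in $F$, then such a step is pure of degree $p$. Otherwise it is generated by a $p$-th root of unity, and so it is cyclic. Take the last nontrivial step of the refined tower.
\end{proof}

\begin{proposition} \label{prop41b}
There is an absolute constant $\eta>0$ such that every number field $F$ has $O(X D_F^{-1-\eta})$ basic extensions $K$ with $D_K \leq X$. Only $O(X^{7/9})$ of them are of kind (ii) or (iii).
\end{proposition}

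\begin{proof}
For kind (i), apply Propositions \ref{prop31a} and \ref{prop32c} with $Y = X/D_F^2$ and $Y = X/D_F^3$. By Lemmas \ref{lem33a} and \ref{lem33b}, there are $O(X^{7/9})$ extensions of kind (ii). There are none unless $X \geq D_F^5$, and in that case $X^{7/9} \leq X D_F^{-10/9}$. If $K$ contains a root of unity of order $p$, then $p-1 \leq [K:\bQ] \ll \log 2X$. So there are $O(X^{1/4})$ extensions of kind (iii). There are none unless $X \geq D_F^2$, and in that case $X^{1/4} \leq X D_F^{-3/2}$.
\end{proof}

From now on, $\eta$ is the constant in Proposition \ref{prop41b}.

\begin{proposition} \label{prop41c}
Let $\beta \geq 1$. If $N(\cB; X) \ll_{\cB} X^{\beta}$, then $N(\cT_{\cS}(\cB); X) \ll_{\cB, \beta} X^{\beta}$.
\end{proposition}

\begin{proof}
Write $\cT := \cT_{\cS}(\cB)$ and $M(X) := \sup_{1 \leq x \leq X} N(\cT; x)/x^{\beta}$. This is finite by the theorems of Hermite and Minkowski. If $D_F \leq x$, then $x D_F^{-1-\eta} \leq x^{\beta} D_F^{-\beta-\eta}$. So Lemma \ref{lem41a} and Proposition \ref{prop41b} give
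$$
M(X) \leq O_{\cB}(1) + C \sum_{\substack{F \in \cT \\ D_F \leq X}} D_F^{-\beta-\eta}.
$$
Let $Z \geq 1$. The terms with $D_F \leq Z$ contribute at most $N(\NF; Z)$ to the sum. By a dyadic decomposition, the other terms contribute $O_{\beta}(M(X) Z^{-\eta})$. If $Z$ is large enough in terms of $\beta$, then
$$
M(X) \leq O_{\cB}(1) + C N(\NF; Z) + \tfrac{1}{2} M(X).
$$
Hence $M(X)$ is bounded independently of $X$.
\end{proof}

\subsection{Main theorems} \label{Sub42}

Theorem \ref{thm1b}(1) is the case $\cB = \{k\}$ of the following result.

\begin{theorem} \label{thm42a}
Suppose that $N(\cB; X) \ll_{\cB} X$, and that no field in $\cB$ is a proper $\cS$-extension of a field in $\cT := \cT_{\cS}(\cB)$. Then $c := \sum_{F \in \cT} c_{\cS}(F)$ converges and
$$
N(\cT; X) = N(\cB; X) + cX + o(X).
$$
\end{theorem}

\begin{proof}
By Proposition \ref{prop41c}, we have $N(\cT; X) \ll_{\cB} X$. Therefore
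\begin{equation} \label{eq42a}
\sum_{\substack{F \in \cT \\ D_F > Z}} D_F^{-1-\eta} \ll_{\cB} Z^{-\eta}.
\end{equation}
Propositions \ref{prop24b} and \ref{prop41b} show that $c_{\cS}(F) \ll D_F^{-1-\eta}$, so the series $c$ converges.

For $F \in \cT$, let $\cM_F$ be the set of quadratic extensions of $F$, together with the cubic ones if $\cS$ contains ``cubic''. Then $\cM_F \subseteq \cT \setminus \cB$ and $N(\cM_F; X) \sim c_{\cS}(F) X$. If $K \in \cM_F \cap \cM_{F'}$ with $F \neq F'$, then $F$ and $F'$ are distinct maximal subfields of $K$, so $K=FF'$. Thus two of these sets have at most one element in common. For fixed $Z$, it follows that
$$
N \Bigl( \bigcup_{\substack{F \in \cT \\ D_F \leq Z}} \cM_F ; X \Bigr) = X \sum_{\substack{F \in \cT \\ D_F \leq Z}} c_{\cS}(F) + o(X).
$$

Let $K \in \cT \setminus \cB$ be outside this union with $D_K \leq X$, and choose $F$ as in Lemma \ref{lem41a}. By Proposition \ref{prop41b} and \eqref{eq42a}, the case $D_F > Z$ accounts for $O_{\cB}(X Z^{-\eta})$ fields $K$. If $D_F \leq Z$, then $K/F$ is of kind (ii) or (iii), or is a cyclic or pure cubic extension. By Proposition \ref{prop41b} and Lemma \ref{lem33a}(1), this case accounts for $O_Z(X^{7/9})$ fields. Now let $X \to \infty$ and then $Z \to \infty$.
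\end{proof}

\begin{corollary} \label{cor42b}
For every $n \geq 1$, the limit
$$
\mu_n := \lim_{X \to \infty} \frac{\# \{ K \in \cT_{\cS}(k) : D_K \leq X, \ [K:\bQ] \geq n \}}{N(\cT_{\cS}(k); X)}
$$
exists. There are $a = a(k) > 0$ and an absolute $b>0$ such that $e^{-an} \ll_k \mu_n \ll_k e^{-bn}$.
\end{corollary}

\begin{proof}
The proof of Theorem \ref{thm42a} shows that $c \mu_n$ is the sum of those terms $c_m(F)$ of $c$ for which $m[F:\bQ] \geq n$. These fields satisfy $D_F \gg 22^{n/3}$, so the upper bound follows from \eqref{eq42a}.

By \cite{GS64}, some quadratic field has an infinite $2$-class field tower. This tower is a pro-$2$ extension of $\bQ$, so it contains an infinite chain $\bQ \subset L_1 \subset L_2 \subset \cdots$ of quadratic steps. The fields $kL_j$ lie in $\cT_{\cS}(k)$ and have bounded root discriminant. For $n \geq [k:\bQ]$, one of them, say $F$, has degree between $n$ and $2n$. The class number formula and Zimmert's bound give $\kappa_F \gg 2^{r_2} D_F^{-1/2}$. Hence
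$$
c \mu_n \geq c_2(F) \gg \zeta(2)^{-2n} D_F^{-5/2} \geq e^{-an}
$$
for a suitable $a$. For $n < [k:\bQ]$ we have $\mu_n=1$.
\end{proof}

\begin{corollary} \label{cor42c}
Let $\cS = \{ \text{quadratic} \}$ and let $\cF$ be the set of extensions of $k$ whose Galois closure over $k$ has nilpotent Galois group. Then $N(\cF; X) \sim N(\cT_{\cS}(k); X)$.
\end{corollary}

\begin{proof}
The set $\cT_{\cS}(k)$ consists of the fields in $\cF$ whose degree over $k$ is a power of $2$. Every subgroup of a nilpotent group is subnormal, so every field in $\cF$ is a tower of Galois extensions over $k$. By Proposition \ref{prop41c}, the estimate \eqref{eq42a} holds with $\cF$ in place of $\cT$.

Suppose that $K \in \cF$ and that an odd prime $p$ divides $[K:k]$. A nilpotent group is the product of its Sylow subgroups, so $K$ is cyclic of degree $p$ over some $F \in \cF$. By Proposition \ref{prop41b} and Lemma \ref{lem33a}, the number of such $K$ with $D_K \leq X$ is $O_k(X Z^{-\eta}) + O_Z(X^{7/9})$ for every $Z$. Hence it is $o(X)$.
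\end{proof}

Let $\cR$ be the set of number fields which are not a Galois, radical or cubic extension of any proper subfield. In particular, a field in $\cR$ has no nontrivial automorphism.

\begin{corollary} \label{cor42d}
For every $\beta \geq 1$, we have $N(\NF; X) \ll_{\beta} X^{\beta}$ if and only if $N(\cR; X) \ll_{\beta} X^{\beta}$. Conjecture \ref{conj1a} holds if and only if $N(\cR; X)/X$ has a finite limit.
\end{corollary}

\begin{proof}
Let $\cS$ contain all four types. Induction on the degree shows that $\NF = \cT_{\cS}(\cR)$, so the first claim follows from Proposition \ref{prop41c}. Each condition in the second claim implies $N(\cR; X) \ll X$. Theorem \ref{thm42a} then gives $N(\NF; X) - N(\cR; X) \sim cX$ with $c>0$, which proves the equivalence.
\end{proof}

\end{document}
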